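\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Property}
\newtheorem{rema}[theo]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
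\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Fb}{\overline{\mathcal{F}}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\RG}{R\Gamma_{\mathfrak{S}}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Rep}{Rep}

\title[Crystalline and \'etale cohomology in all degrees]{Comparison between crystalline and \'etale cohomology of Shimura varieties in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

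\begin{abstract}
Consider a Shimura variety of Hodge type, proper or not, with hyperspecial level at an odd prime $p$. Take coefficients in a representation whose highest weights satisfy $\langle\lambda+\rho,\alpha^\vee\rangle\le p-2$ for all roots $\alpha$. We show that the \'etale, log crystalline and Hodge cohomology groups have the same elementary divisors, in every degree and modulo every power of $p$, and we describe the Breuil--Kisin module that relates them. The prime $p$ may be smaller than the degree and than the dimension. The statement becomes false if $p-2$ is replaced by $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the integral model of a Shimura variety of Hodge type at an odd prime $p$ where the level is hyperspecial. It is defined over an unramified extension $\cO$ of $\ZZ_p$ and has a smooth toroidal compactification $\Xb$. A $\ZZ_p$-representation $V$ of the group $G$ gives a local system $\FF(V)$ on the generic fibre, and a log crystal $\Fb(V)$ with a filtered de Rham complex $\DR(V)$. Suppose that every highest weight $\lambda$ of $V$ satisfies
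\begin{equation}\label{small}
\langle\lambda+\rho,\alpha^\vee\rangle\le p-2\qquad\text{for all roots }\alpha .
\end{equation}
We prove that in every degree $m$, and modulo every $p^n$, there are isomorphisms of $\cO$-modules
\[
H^m_{\et}(X_{\overline K},\FF_n(V))\otimes\cO\;\simeq\;H^m_{\cris}(\Xb_n/\cO_n,\Fb_n(V))\;\simeq\;\bigoplus_iH^m(\Xb_n,\gr^i\DR(V))
\]
(Theorem \ref{main}). They follow from a structure theorem for a Breuil--Kisin module from which the first two groups are recovered canonically (Theorem \ref{mainBK}). Condition \eqref{small} involves neither $m$ nor $\dim X$. For constant coefficients it says that $p$ exceeds the Coxeter number. This means $p>2g$ for the Siegel variety of dimension $g(g+1)/2$, and $p>a+b$ for a unitary variety of signature $(a,b)$ and dimension $ab$. The theorem is false with $p$ in place of $p-2$, and we leave open the one intermediate value (paragraph \ref{sharp}).

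\bigskip

Rozensztajn \cite{Roz} compares the first two groups in the unitary case when $m+t(V)\le p-2$, where $t(V)$ is the degree in which $V$ appears in the cohomology of a power of the universal abelian scheme. In the Siegel case her result is rational, and Inoue \cite{Ino} has now proved the rational comparison for all Hodge types. Results that keep the torsion are due to Faltings \cite[Theorem 5.3]{Fal}, to Mokrane--Tilouine \cite{MT} for Siegel varieties, and to Lan--Suh \cite{LS} for PEL varieties; see also \cite{IKY} for proper varieties of abelian type. All of them lie in the Fontaine--Laffaille range: $p$ must exceed the degree, or the dimension, plus the length of the Hodge filtration of $V$. In that range they give more than we do, since they recover the Galois representation from the filtered $\varphi$-module. Outside it, the general theory \cite{BMS,BS22} gives only an inequality between lengths. Ortiz \cite{Ort} conjectures that \'etale and de Rham cohomology modulo $p$ contain the same Hecke eigensystems for all restricted weights, and proves cases for $U(2,1)$ and $GSp_4$ with generic weights and eigensystems. Corollary \ref{hecke} gives this for proper $X$ and all weights satisfying \eqref{small}, without genericity.

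Our method is to bound how far the differential of prismatic cohomology can lower the Hodge weight. We show that a coefficient of valuation $v$ lowers it by at most $(p-2)v$. Since Frobenius multiplies valuations by $p$, this forces the differential to be constant. In the Fontaine--Laffaille range such a bound is automatic, and the comparison of valuations is familiar (see \cite{Min,LL}).

\bigskip

One difficulty is that the bound has to come from the group $G$. We deduce it from the linkage principle and from an inequality on root systems, proved in Section \ref{reps}. The use of linkage and of Verma modules is inspired by the BGG complexes of \cite{FC,PT}, and by their derived form in \cite{Ort}.

Another difficulty is to bring the Lie algebra of $G$ to bear on prismatic cohomology. In Section \ref{sheaves} we factor the Frobenius of the prismatization of Drinfeld and Bhatt--Lurie \cite{Dri,BL}, and we compare one of the factors with a morphism of stacks that depends only on $G$ and the Hodge cocharacter. This requires nilpotent divided powers, as in the sheared de Rham stacks of Bhatt, Kanaev, Mathew, Vologodsky and Zhang (see \cite[Remark 2.2.11]{Bha} and \cite{Bar}).

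Section \ref{objects} lists the properties of $X$ that are used. The bound is established in Section \ref{structures}, and the theorems are stated and proved in Section \ref{comparison}.

\section{The objects considered}\label{objects}

\subsection{The data}

Fix $p>2$ and a finite field $k$ of characteristic $p$. We write $\WW$ for the Witt vectors and put $\cO=\WW(k)$, $K=\cO[1/p]$. An index $n\ge1$ denotes reduction modulo $p^n$, and $n=\infty$ means no reduction. Let $\fS=\cO[[u]]$, with $\varphi(u)=u^p$, and let $E=u-p$.

Let $G$ be a reductive group over $\ZZ_p$, and $\Rep(G)$ the category of its representations on finite free $\ZZ_p$-modules. We enlarge $k$ so that $G_\cO$ is split; this does not change any elementary divisors. Let $\mu$ be a minuscule cocharacter of $G_\cO$. It grades every representation, $V_\cO=\bigoplus V_i$, and the Lie algebra is $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$. Let $P=MU$ be the parabolic subgroup that stabilizes the filtrations $\bigoplus_{j\ge i}V_j$, so that $M$ and $U$ have Lie algebras $\fg_0$ and $\fg_1$. Put $\Fl=G/P$ and $d=\dim\Fl$. We identify the big cell of $\Fl$ with the vector group $U^-$ of Lie algebra $\fg_{-1}$.

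\subsection{The geometric situation}

The proofs apply to any $X$ with the following three properties.

\begin{hyp}\label{h1}
$X=\Xb\setminus D$, where $\Xb$ is proper and smooth over $\cO$ and $D=\sum_{a\in J}D_a$ is a relative divisor with strict normal crossings.
\end{hyp}

\begin{hyp}\label{h2}
$\Xb$ carries a $G$-torsor $\cT$ with an integrable logarithmic connection, and a reduction $\cT_P$ of $\cT$ to $P$. The Kodaira--Spencer map $T_{\Xb}(-\log D)\to\cT_P\times^P(\fg/\operatorname{Lie}P)$ is an isomorphism.
\end{hyp}

We put $\Fb(V)=\cT\times^GV$ and write $\DR(V)$ for its logarithmic de Rham complex, with the Hodge filtration.

\begin{hyp}\label{h3}
The absolute log prismatic site of $(\Xb,D)$ carries a $G$-torsor $\cP$ with a Frobenius structure. On prisms over $(\fS,E)$ the Frobenius $\varphi^*\cP[1/E]\simeq\cP[1/E]$ equals $\mu(E)$ in suitable local trivializations. The crystalline realization of $\cP$ is $\cT$, and the reduction to $P$ of $\varphi^*\cP$ modulo $E$ defined by the Frobenius is $\cT_P$.
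\end{hyp}

We put $\cP_V=\cP\times^GV$ and write $\FF(V)$ for its \'etale realization on $X_K$.

\subsection{Shimura varieties of Hodge type}

These properties hold for the integral canonical models of Hodge type, with sufficiently small level away from $p$. The scheme $\Xb$ and the torsors $\cT$, $\cT_P$ are constructed in \cite{Kis,MP}. The Kodaira--Spencer map is invertible on $X$, by the description of the complete local rings in \cite{Kis}. It is invertible on $\Xb_K$ by \cite{Mum}. Its determinant is thus a unit outside codimension $2$, hence everywhere.

Over $X$, Property \ref{h3} is proved in \cite{IKY}, and $\FF(V)$ is the usual automorphic local system. By \cite[Theorem A]{Ino}, the torsor $\cP$ and its Frobenius extend to $(\Xb,D)$, compatibly with the \'etale realization. The other assertions extend from $X$, which is schematically dense in each $\Xb_n$. Indeed, having relative position $\mu$ is a closed condition, because $\mu$ is minuscule. Next, let $V_{\rm ab}$ be the faithful representation that gives the $H^1$ of the abelian scheme. Then $\Fb(V_{\rm ab})$ is a log $F$-crystal \cite[1.3]{MP}. Restriction of locally free log $F$-isocrystals to $X_1$ is fully faithful (\cite[Theorem 1.1]{Ke1}, \cite[Theorem 6.4.5]{Ke2}). So the isomorphism over $X$ between $\Fb(V_{\rm ab})$ and the crystalline realization of $\cP_{V_{\rm ab}}$ extends after inverting $p$. By density it and its inverse are integral, and it respects the tensors and the filtrations.

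\section{Representations of $G$}\label{reps}

\subsection{Small weights}\label{smallweights}

Fix a split maximal torus of $M$. Let $\Sigma\supset\Sigma_M$ be the root systems and $W_G\supset W_M$ the Weyl groups. Choose positive roots so that $\mu$ is dominant, and let $\rho$ be their half-sum.

We call $V\in\Rep(G)$ \emph{small} if all the highest weights of $V_K$ satisfy \eqref{small}. Its dual is then small too. The Weyl modules with such highest weights are simple modulo $p$ and have no nontrivial extensions with one another \cite[II.5.6, II.4.13, B.4]{Jan}. Hence $V_\cO$ is a direct sum of Weyl modules.

\subsection{An inequality}

Let $\lambda$ be a dominant weight satisfying \eqref{small}, and let $\Xi$ be the convex hull of $W_G(\lambda+\rho)$. Every $\xi\in\Xi$ satisfies $|\langle\xi,\alpha^\vee\rangle|\le p-2$ for all roots $\alpha$.

\begin{lemm}\label{roots}
Let $\xi,\xi'\in\Xi$ and $\gamma\in\ZZ\Sigma$, and let $\beta$ be a sum of $r$ roots. If $p\gamma=\xi-\xi'+\beta$, then $p\langle\gamma,\mu\rangle\le(p-1)r$.
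\end{lemm}

\begin{proof}
Both sides are additive over the irreducible components of $\Sigma$. We may therefore assume that $\Sigma$ is irreducible, that $\mu$ is not central, and that $\gamma\ne0$. There are two cases.

Suppose that $\Sigma$ has type $A$, $C$ or $D$ and that $\mu=(\pm\frac12,\dots,\pm\frac12)$ in the usual coordinates. Let $S$ be the support of $\gamma$ and $\|\cdot\|$ the $\ell^1$-norm. We claim that
\[
\sum_{j\in S}|\xi_j-\xi'_j|\le(p-2)\|\gamma\| .
\]
In type $A$, all coordinates of all points of $\Xi$ lie in one interval of length $p-2$, and $|S|\le\|\gamma\|$. In types $C$ and $D$ we have $|\xi_j|+|\xi_l|\le p-2$ for $j\ne l$, so $\sum_S|\xi_j|\le\frac{p-2}2\max(|S|,2)$. The same holds for $\xi'$, and $\max(|S|,2)\le\|\gamma\|$ because $\|\gamma\|$ is even. This proves the claim. Roots have norm $2$, so $p\|\gamma\|\le(p-2)\|\gamma\|+2r$. Hence $\langle\gamma,\mu\rangle\le\frac12\|\gamma\|\le r/2$.

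In the other case, $\Sigma$ has type $B$ or $D$ with $\mu=(1,0,\dots,0)$, or type $E_6$ or $E_7$. Use the Euclidean norm for which long roots have square length $2$. Then $|\mu|^2$ equals $1$, $1$, $4/3$, $3/2$ respectively. The set $\{|\langle\xi,\alpha^\vee\rangle|\le p-2\text{ for all }\alpha\}$ is the union of the alcoves at the origin for $W_G\ltimes(p-2)\ZZ\Sigma$. So it is the Voronoi cell of $(p-2)\ZZ\Sigma$ \cite[Chapter 21]{CS}, and $2|(\xi,\gamma)|\le(p-2)|\gamma|^2$ on $\Xi$. Pairing our equation with $\gamma$ gives $2|\gamma|^2\le\sqrt2\,r|\gamma|$. Hence $\langle\gamma,\mu\rangle\le|\mu|r/\sqrt2$. Finally, \eqref{small} forces $p\ge5$ in types $B$ and $D$, and $p\ge13$ in type $E$. In each case $|\mu|/\sqrt2\le1-1/p$.
\end{proof}

\subsection{Consequence for extensions}

\begin{prop}\label{linkage}
Let $L$ be the Weyl module of highest weight $\lambda$, and let $A$, $B$ be $M_k$-subquotients of $L_k\otimes\wedge^\bullet\fg_{-1}$. Let $Q$, $H$ be finite-dimensional representations of $M_k$. Suppose that the weights of $Q$ are sums of $r$ roots, and that the weights of $H$ lie in $p\ZZ\Sigma$ and have $\mu$-degree $s$. If $\Ext^\bullet_{M_k}(A,B\otimes Q\otimes H)\neq0$, then $s\le(p-1)r$.
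\end{prop}

\begin{proof}
If we subtract from $\rho$ a sum of distinct positive roots, we stay in the convex hull of $W_G\rho$. Hence $\kappa+\rho\in\Xi$ for every weight $\kappa$ of $A$ or of $B$.

Some composition factors of $A$ and of $B\otimes Q\otimes H$ lie in the same block. By the linkage principle \cite[II.6.17]{Jan}, their highest weights lie in one orbit of $W_M\ltimes p\ZZ\Sigma_M$ for the dot action. This action can be computed with $\rho$, which differs from the half-sum for $M$ by a $W_M$-invariant vector. Thus
\[
\kappa+\rho=w(\kappa'+\rho+\beta+p\gamma_0)+p\gamma_1 ,
\]
where $\kappa,\kappa',\beta,p\gamma_0$ are weights of $A,B,Q,H$, and $w\in W_M$, $\gamma_1\in\ZZ\Sigma_M$. Apply Lemma \ref{roots} to $\gamma=w\gamma_0+\gamma_1$, for which $p\langle\gamma,\mu\rangle=s$.
\end{proof}

\section{The sheaves}\label{sheaves}

\subsection{Nilpotent divided powers}

A stack will mean an fpqc sheaf of spaces on the $\fS$-algebras $R$ in which $(p,u)$ is nilpotent. Formulas that define stacks are to be sheafified, and quotients by $E$ are derived. We write $\DD(\mathcal Z)$ for the $\infty$-category of quasi-coherent complexes, and $\iota:\mathcal Z_0\to\mathcal Z$ for the locus where $E=0$ in $R$. The stacks $\cX,\cX',\cY,\cB,\cB'$ below are colimits of affine formal schemes flat over $\fS$. For them $\iota_*\iota^*$ is the cone of $E$, and $\iota_*$ commutes with pullback.

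Let $\Ga^\sharp$ be the divided power envelope of $0$ in $\Ga$. The projection $\WW\to\Ga$ identifies it with the kernel of the Frobenius $F$ of $\WW$, and $\WW/\Ga^\sharp=F_*\WW$ \cite{Dri}. Let $I\subset\Ga^\sharp$ be the subsheaf of divided power sequences that are eventually zero. It is an ideal of $\WW$, and an increasing union of finite free schemes. Its algebra of distributions is a polynomial ring in one variable $\partial$. We denote by $R'$ the cone of $I(R)\to R$, which is an animated ring.

Put $Z=(\Ga^\sharp)^d$ and $\Zh=I^d$. We write $Z/E$ for the quotient stack of $Z$ by the action $z\mapsto z+Ea$ of $Z$, and similarly for $\Zh$ and $Z/\Zh$.

\begin{lemm}\label{pd}
Let $g$ be a morphism of stacks.
\begin{enumerate}
\item If the fibres of $g$ are locally colimits of finite locally free schemes, then $g^*$ has a left adjoint $g_\natural$, which commutes with base change.
\item The homology and cohomology of $I^n$ are computed by the Koszul complexes of $\partial_1,\dots,\partial_n$.
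\item If the fibres of $g$ are locally $(Z/\Zh)/E$ or $B(Z/\Zh)$, then $g^*$ is fully faithful.
\end{enumerate}
\end{lemm}

\begin{proof}
For a finite locally free algebra $R\to S$ the left adjoint is $S^\vee\otimes_S-$, and it commutes with base change. For a colimit of such schemes, take the colimit of these functors. Compatibility with base change allows us to descend, which gives (1).

By (1) and the Barr--Beck theorem, $\DD(BI^n_R)$ is the category of modules over the distribution algebra $R[\partial_1,\dots,\partial_n]$. This gives (2).

By (2) and the Poincar\'e lemma with divided powers, $R\Gamma(Z/\Zh,A)=A$ for all $A\in\DD(R)$. So pullback along a $Z/\Zh$-torsor is fully faithful. Each stack in (3) is the base of such a torsor, whose total space is $Z/\Zh$ or a point. This gives (3).
\end{proof}

\subsection{The prismatization}

Let $\cA=[\mathbb A^1/\Gm]^J$. The divisors $D_a$ define a smooth morphism $\Xb\to\cA$. The $\delta$-structure makes $\WW(R)$ an $\fS$-algebra, and Teichm\"uller representatives give a map $\cA(R)\to\cA(\WW(R))$. For a sheaf $B$ of $\WW$-algebras, put
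\[
\Xb\langle B\rangle(R)=\Xb(B(R)/E)\times_{\cA(B(R)/E)}\cA(R).
\]
We obtain morphisms
\[
\cX=\Xb\langle\WW\rangle\xrightarrow{\ \varpi\ }\cX'=\Xb\langle\WW/I\rangle\longrightarrow\cY=\Xb\langle F_*\WW\rangle ,
\]
whose composite we call $F$. When $D$ is empty, $\cX$ is the relative prismatization of \cite{BL}.

Locally $\Xb$ is \'etale over a $\Gm^d$-torsor on an open substack of $\cA$. The maps $\WW\to\WW/I\to F_*\WW$ are surjections of sheaves with nil kernels. Therefore $\varpi$, $F$ and $\cX'\to\cY$ are surjective. Their fibres are locally $\Zh/E$, $Z/E$ and $(Z/\Zh)/E$, where $z$ multiplies the coordinates by $1+z_j$.

A \emph{chart} is an affine formal scheme $\fU$ \'etale over $\Xb$, with \'etale coordinates $x_j$, such that the components $D_a$ meeting $\fU$ are cut out by distinct coordinates and the other coordinates are units. Let $\widetilde\fU=\fU\times\Spf\fS$, with $\varphi(x_j)=x_j^p$. This is a log prism. Each of its $R$-points lifts to a $\delta$-point with values in $\WW(R)$, which gives a map $\widetilde\fU\to\cX$.

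\begin{lemm}\label{charts}
The $\widetilde\fU$ cover $\cX$. Their fibre products over $\cX$ are their products in the log prismatic site of $(\Xb,D)$ over $\fS$.
\end{lemm}

\begin{proof}
Let $\mathfrak Q=\widetilde\fU^0\times_\cA\dots\times_\cA\widetilde\fU^n$, formed over $\fS$. It is obtained from the product by adjoining, as units, the ratios of the equations of each $D_a$. It is a smooth $\delta$-scheme, and $\fU^0\times_{\Xb}\dots\times_{\Xb}\fU^n$ is locally cut out in it by $E$ and a regular sequence $(g_l)$.

An $R$-point of the fibre product over $\cX$ consists of a point $q\in\mathfrak Q(R)$ and elements $y_l\in\WW(R)$ with $g_l(\tilde q)=Ey_l$, where $\tilde q$ is the $\delta$-lift of $q$. Since $\WW(R)$ is the cofree $\delta$-ring on $R$, this is an $R$-point of the prismatic envelope $\cO_{\mathfrak Q}\{g_l/E\}$. That envelope is flat over $\fS$ \cite[Proposition 3.13]{BS22}, and it is the product in the log prismatic site \cite{Kos}.

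For the covering statement, coordinates reduce us to showing that a unit of $\WW(R)/E$ is locally a Teichm\"uller representative. This is the covering statement for the ordinary prismatization of $\Gm$, proved in \cite{BL}.
\end{proof}

By descent, $\cP$ is thus a torsor on $\cX$. We put $\RG(V)=R\Gamma(\cX,\cP_V)$; this is the log prismatic cohomology of $\cP_V$.

Since $F[x]=[x^p]$, the stack $\cY$ is the base change of $\varphi^*\cX=\cX\otimes_{\fS,\varphi}\fS$ along the $p$-th power map of $\cA$. Let $\cQ$ be the pullback of $\cP$ along $\cY\to\varphi^*\cX\to\cX$. Then $F^*\cQ=\varphi^*\cP$. The map $\cY\to\varphi^*\cX$ is a root stack, so pullback along it does not change cohomology. As $\varphi$ is finite and flat on $\fS$, we get
\begin{equation}\label{frob}
R\Gamma(\cY,\cQ\times^GV)=\varphi^*\RG(V).
\end{equation}
The Frobenius $\varphi^*\RG(V)\to\RG(V)[1/E]$ is $F^*$ followed by the Frobenius of $\cP$.

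\begin{lemm}\label{dR}
Modulo $E$, the map $F$ factors as $\cX_0\to\Xb\to\cY_0$. The first map is a gerbe with group locally $Z$. The \v Cech nerve of the second consists of the log divided power envelopes of the diagonals, and $\cQ|_{\cY_0}$ is the crystal $\cT$. In particular
\[
\varphi^*\RG(V)\otimes^L_\fS\fS/(E,p^n)=R\Gamma_\cris(\Xb_n/\cO_n,\Fb_n(V)),
\]
and $\RG(V)$ is a perfect complex.
\end{lemm}

\begin{proof}
If $E=0$ in $R$, then the image $[p]-p$ of $E$ in $\WW(R)$ is the Verschiebung of a unit. Multiplication by $E$ on the sheaf $\WW$ then has kernel $\Ga^\sharp$ and cokernel $\Ga$, and $F_*\WW/E$ is the cone of $\Ga^\sharp\to\Ga$. This gives the factorization and the description of both maps. (So $\cY_0$ is the log de Rham stack; compare \cite{Bar}.)

Let $\Delta$ be one of the envelopes, formed from charts, and let $S$ be the completed divided power envelope of $(E)$ in $\fS$. Then $(\Delta\widehat\otimes S,(p))$ is a prism over $\fS$ through $\varphi$, and the value of $\cP$ on it is the value of $\cQ$. By the crystal property it is also the base change of the value of $\cP$ on $(\Delta,(p))$, which defines the crystalline realization. Reducing along $S\to\cO$ identifies $\cQ|_{\cY_0}$ with $\cT$.

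The formula now follows from \eqref{frob} and the \v Cech--Alexander computation of crystalline cohomology. Finally $\varphi^*\RG(V)$ is complete and is perfect modulo $E$. So it is perfect, and so is $\RG(V)$.
\end{proof}

\subsection{Constructions that depend only on $G$}\label{model}

Let $\cB(R)$ classify a $G$-torsor over $R$ together with a point of its flag variety with values in $R/E$. Define $\cB'(R)$ in the same way, with $R'/E$ in place of $R/E$. The natural map
\[
\pi:\cB\to\cB'
\]
is surjective. Its fibre at the base point is $\Zh/E$, as one sees in the big cell.

The stack $\cB$ is the classifying stack of the dilatation $\mathcal G$ of $G$ along $P$ at $E=0$. The points of $\mathcal G$ in an algebra without $E$-torsion are the $g\in G$ for which $\mu(E)g\mu(E)^{-1}$ is integral. So a representation $L$ of $G_\cO$ gives a vector bundle $L^+=\bigoplus_iE^{-i}L_i\otimes\fS$ on $\cB$. It also gives a vector bundle on $\cB'$, still written $L$. Put
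\[
\cK=\pi_\natural L^+ .
\]
All these objects are equivariant for the action of $\Gm$ on $\fS=\cO[[E]]$ that gives $E$ weight $1$. We write $\{s\}$ for the twist that raises weights by $s$. Thus $E$ is a map $\cO\{1\}\to\cO$.

When $E=0$, the rings $R/E$ and $R'/E$ are the trivial square-zero extensions of $R$ and $R'$ by a free module of rank one in homological degree $1$. Let $N$ be the vector group with Lie algebra $\fg_{-1}\{1\}$, on which $P$ acts through $M$. Put $N'(R)=N(R')$ and $\Fl'(R)=\Fl(R')$. Then $\pi$ factors modulo $E$ as
\[
\cB_0=B(P\ltimes N)\xrightarrow{\ \pi_1\ }\cB''=B(P\ltimes N')\xrightarrow{\ \pi_2\ }\cB'_0 .
\]
Here $\pi_1$ is a gerbe with group $\Zh$. The map $\pi_2$ is a base change of $BP=[G\backslash\Fl]\to[G\backslash\Fl']$, and has fibre $\Zh$.

By Lemma \ref{pd}(2), the cohomology of $N'^n$ is the de Rham complex $\Omega^\bullet_{N^n}$. Let $A,B\in\DD(\cB''/\Gm)$ have restrictions $A^\circ,B^\circ$ to $B(P\times\Gm)$. Descent gives
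\begin{equation}\label{tot}
\RHom(A,B)=\Tot_n\RHom_{P\times\Gm}(A^\circ,B^\circ\otimes\Omega^\bullet_{N^n}).
\end{equation}
The complex $\Omega^\bullet_{N^n}$ has weights $\le0$, and its part of weight $0$ is $\cO$.

Consider the Koszul complex of representations of $M$
\[
\Kos_i=[\cdots\to L_{2-i}\otimes\wedge^2\fg_{-1}\to L_{1-i}\otimes\fg_{-1}\to L_{-i}],
\]
which ends in degree $0$ and has $\mu$-degree $-i$. It is zero for almost all $i$. We pull it back to $\cB''$ and put
\[
\cN_i=\pi_{2\natural}\Kos_i,\qquad\cN(r,s)=\iota_*\cN_{s-r}\{s\}\in\DD(\cB'/\Gm).
\]

\begin{lemm}\label{pieces}
\begin{enumerate}
\item $\iota^*\cK$ has a finite filtration whose graded pieces are the $\cN_i\{i\}$.
\item Choose $c$ with $L^+\subset\pi^*L\{-c\}$. At the base point of $\cB'$, the adjoint map $\cK\to L\{-c\}$ is an isomorphism in all large weights.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $B=\pi_{1\natural}\iota^*L^+$. On $\iota^*L^+$, the group $P$ acts through $M$, and $N$ acts as $U^-$ does on $L$. By Lemma \ref{pd}, $B^\circ=\bigoplus_i\Kos_i\{i\}$. Take the largest $i$ that occurs. By \eqref{tot}, the inclusion of $\Kos_i\{i\}$ in $B^\circ$ extends to a map to $B$. Repeat the argument with its cone, and then apply $\pi_{2\natural}$.

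(2) At the base point, $\pi_\natural\pi^*L$ is $L$ tensored with the completed Koszul complex of $E\partial_1,\dots,E\partial_d$ on $\fS[\partial_1,\dots,\partial_d]$, where the $\partial_j$ have weight $0$. In each weight $\ge d$ this is the Koszul resolution of $L$. The quotient $\pi^*L\{-c\}/L^+$ has finitely many weights. So does its image under $\pi_\natural$, which is again a Koszul complex.
\end{proof}

\subsection{Geometric interpretation}

By Property \ref{h3}, the trivializations of $\varphi^*\cP$ in which the Frobenius becomes $\mu(E)$ form a $\mathcal G$-torsor. This gives a map $f:\cX\to\cB$. Its underlying $G$-torsor is $F^*\cQ$, and $f^*V^+=\cP_V$.

\begin{prop}\label{square}
There is a map $f':\cX'\to\cB'$, with underlying $G$-torsor the pullback of $\cQ$, such that $f'\varpi=\pi f$. The resulting square is cartesian modulo $E$.
\end{prop}

\begin{proof}
\emph{Construction.} The \v Cech nerve of $R\to R'$ consists of the ordinary rings $R^{(n)}=R\oplus I(R)^n$. The formula $z\mapsto z^l/l!$, for $l\ge1$, defines an endomorphism of the scheme $\Ga^\sharp$ that preserves $I$. So the ideal $I(R)^n$ of $R^{(n)}$ has divided powers, and each of its elements $z$ defines an element $\tilde z$ of $\Ga^\sharp(R^{(n)})\subset\WW(R^{(n)})$. (This is Zink's embedding of a divided power ideal in the Witt vectors \cite{Zin}.) Put
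\[
\theta:\WW(R)\oplus I(R)^n\to\WW(R^{(n)}),\qquad\theta(w,z)=w+\tilde z .
\]
The source is the \v Cech nerve of $\WW(R)\to\WW(R)/I(R)$. We claim that $\theta$ is a map of simplicial $\WW(R)$-algebras and that $F\theta(w,z)=Fw$. These identities make sense with $\Ga^\sharp$ in place of $I$, and then concern morphisms of flat affine $\ZZ_p$-schemes. After inverting $p$ they are clear, since $\theta$ becomes the inclusion $(w,z)\mapsto(w,w+z_1,\dots,w+z_n)$ into $\WW^{n+1}$.

The \v Cech nerves of $\varpi$ and $\pi$ are
\[
\cX^{(n)}=\Xb\langle\WW\oplus I^n\rangle,\qquad\cB^{(n)}(R)=BG(R)\times_{BG(R^{(n)})}\cB(R^{(n)}).
\]
From $\theta$ and $f$ we get maps $\cX^{(n)}(R)\to\cX(R^{(n)})\to\cB(R^{(n)})$. Since $F\theta(w,z)=Fw$, the resulting point of $\cY(R^{(n)})$ comes from $\cY(R)$. So the $G$-torsor is the base change of the value of $\cQ$ over $R$. This defines a simplicial map $\cX^{(\bullet)}\to\cB^{(\bullet)}$, and we let $f'$ be its colimit.

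\emph{The cartesian property.} It suffices to compare the fibres of $\varpi$ and $\pi$ over a chart $\widetilde\fU$ on which the $\mathcal G$-torsor is trivial. We get a pointed map $h:\Zh/E\to\Zh/E$. Compose it with the map from $\Zh/E$ to $U^-/E=[U^-/N]$. Torsors under $N$ on $\Zh$ are trivial, so the composite is given by divided power series
\[
\psi:\Zh\to U^-,\qquad\chi:\Zh\times\Zh\to N,\qquad\psi(0)=0,\quad\psi(z+Ea)-\psi(z)=E\chi(z,a).
\]
There is no $E$-torsion, so Taylor's formula gives $\chi(z,a)\equiv d\psi_z(a)$ modulo $E$.

Now set $E=0$. By Lemma \ref{dR} and Property \ref{h3}, $\psi(z)$ is the Hodge filtration at the point with coordinates $x_j(1+z_j)$, transported to $x$ by the connection. Hence $d\psi_0$ is the Kodaira--Spencer map, which is invertible.

Both fibres are now $\Zh\times B\Zh$. On isomorphism classes $h$ lifts $\psi$, and on automorphism groups it lifts $\chi$. As $\fU$ is flat over $\ZZ_p$, these lifts are given by the divided powers of the components of $\psi$ and $\chi$. The first lift is invertible on each graded piece of the divided power filtration, so it is an automorphism of $\Zh$. (This step would fail for $Z$.) The second is multiplication by the invertible matrix $d\psi_z$. So $h$ is an isomorphism modulo $E$.
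\end{proof}

For $\mathcal M\in\DD(\cB'/\Gm)$, forget the equivariant structure and put
\[
\Psi(\mathcal M)=\RHom_\fS\bigl(\RHom_{\cX'}(f'^*\mathcal M,\cO),\fS\bigr).
\]
This functor is covariant, exact and $\fS$-linear.

\begin{prop}\label{values}
Let $V\in\Rep(G)$ and $L=V^\vee_\cO$. Then $\Psi(\cK)$ and $\Psi(L)$ are the $\fS$-duals of $\RG(V)$ and $\varphi^*\RG(V)$, and the map $\cK\to L\{-c\}$ gives the dual of $E^c$ times the Frobenius. Moreover $\Psi(\iota_*\cN_i)$ is the $\cO$-dual of $R\Gamma(\Xb,\gr^i\DR(V))$.
\end{prop}

\begin{proof}
The base change map $\varpi_\natural f^*L^+\to f'^*\cK$ is an isomorphism on $\cX'_0$, by Proposition \ref{square} and Lemma \ref{pd}(1). Since $E$ is nilpotent in each $R$, it is an isomorphism. As $f^*L^+=\cP_V^\vee$, adjunction gives the value of $\Psi(\cK)$. Lemma \ref{pd}(3) and \eqref{frob} give the value of $\Psi(L)$. The assertion on the Frobenius follows from its description after \eqref{frob}.

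Let $\cX''=\cX'_0\times_{\cB'_0}\cB''$. Base change and adjunction give $\RHom_{\cX'_0}(f'^*\cN_i,\cO)=R\Gamma(\cX'',\Kos_i^\vee)$. The map $\cX_0\to\cX''$ is a base change of the gerbe $\pi_1$. The fibres of $\pi_2$ have no automorphisms, so the group of this gerbe is the whole relative inertia of $\cX_0\to\cX'_0$. That is the subgroup $\Zh$ of the inertia $Z$ of $\cX_0\to\cY_0$. It follows that $\cX''\to\cY_0$ factors through $\Xb$, and that $\cX''\to\Xb$ is a gerbe with group $Z/\Zh$.

The $P$-torsor on $\cX''$ is a reduction of $\cQ$ that agrees with $\cT_P$ on the cover $\cX_0$. So it is $\cT_P$. By Property \ref{h2}, $\cT_P\times^P\Kos_i^\vee=\gr^i\DR(V)$. Lemma \ref{pd}(3) now gives $R\Gamma(\cX'',\Kos_i^\vee)=R\Gamma(\Xb,\gr^i\DR(V))$. Applying $\iota_*$ and dualizing over $\fS$ introduce two shifts, which cancel.
\end{proof}

\section{Structures on the cohomology groups}\label{structures}

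In paragraphs \ref{vanishing} and \ref{bifiltration}, $L$ is a Weyl module whose highest weight satisfies \eqref{small}. All morphisms there are $\Gm$-equivariant.

\subsection{Vanishing of extensions}\label{vanishing}

Put $\Lambda=\{(r,s)\in\ZZ^2:0\le s\le(p-1)r\}$.

\begin{prop}\label{cone}
\begin{enumerate}
\item $\RHom(\cN_i,\cN_{i'}\{s\})=0$ unless $(s+i-i',s)\in\Lambda$.
\item $\RHom(\cN(\kappa),\cN(\kappa'))=0$ unless $\kappa'-\kappa\in\Lambda$.
\item $\RHom(\cN_i,\iota^*L\{s\})=0$ for $s<0$.
\end{enumerate}
\end{prop}

\begin{proof}
By adjunction and \eqref{tot}, $\RHom(\cN_i,\mathcal M)$ is a totalization of the complexes
\[
\RHom_{P\times\Gm}\bigl(\Kos_i,(\pi_2^*\mathcal M)^\circ\otimes\Omega^\bullet_{N^n}\bigr).
\]
Since $\Omega^\bullet_{N^n}$ has weights $\le0$, this proves (3), and (1) for $s<0$.

Now take $s\ge0$ and $\mathcal M=\cN_{i'}\{s\}$. The complexes are $p$-complete, so we may reduce modulo $p$. Only the part of weight $-s$ of $\Omega^\bullet_{N^n}$ contributes. Let $H$ be one of its cohomology groups. It has $\mu$-degree $s$, and by the Cartier isomorphism its weights for the torus of $M$ lie in $p\ZZ\Sigma$.

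By base change, $(\pi_2^*\cN_{i'})^\circ=\Sym(\fg_{-1})\otimes\Kos_{i'}$ as a complex of representations of $M$. Descent along $BM\to BP$ reduces us to the groups
\[
\Ext^\bullet_{M_k}\bigl(A,\;B\otimes\Sym(\fg_{-1})\otimes\cO(U^l)\otimes H\bigr),
\]
where $A$ and $B$ are terms of $\Kos_i$ and $\Kos_{i'}$. Since $\mu$ is central in $M$, only the part $Q$ of $\Sym(\fg_{-1})\otimes\cO(U^l)$ of $\mu$-degree $-r$ contributes, where $r=s+i-i'$. This part is zero if $r<0$. Otherwise it is finite-dimensional, and its weights are sums of $r$ roots. Proposition \ref{linkage} now gives (1).

Finally, $\iota^*\iota_*\mathcal M$ is an extension of $\mathcal M$ by $\mathcal M\{1\}[1]$. As $\Lambda$ is a monoid containing $(1,1)$, assertion (2) follows from (1).
\end{proof}

In particular the filtration of Lemma \ref{pieces}(1) splits, and
\begin{equation}\label{split}
\cK\{r\}/\cK\{r+1\}=\bigoplus_i\cN(r,r+i).
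\end{equation}

\subsection{A double filtration}\label{bifiltration}

For $(x,y)\in\ZZ^2$, put
\[
S_{x,y}=\{(r,s):(p-1)r-s\ge x,\ s\ge y\},\qquad\nu(x,y)=\max\bigl(0,\;y,\;\lceil x/(p-2)\rceil\bigr).
\]
The set $S_{x,y}$ is stable under addition of $\Lambda$. For large $r$ it contains all the indices that occur in \eqref{split}.

Let $\mathcal D_{x,y}\subset\DD(\cB'/\Gm)$ be generated, under colimits and shifts, by two kinds of objects: the $\cN(\kappa)$ with $\kappa\in S_{x,y}$, and the $\cK\{r\}$ for which all the indices in \eqref{split} lie in $S_{x,y}$. By Proposition \ref{cone}, it is left orthogonal to the $\cN(\kappa)$ with $\kappa\notin S_{x,y}$. Let $\tau_{x,y}$ be the right adjoint of its inclusion, and put $\cL_{x,y}=\tau_{x,y}\cK$.

This object has a concrete description. For large $r$, the quotient $\cK/\cK\{r\}$ is a finite extension of objects $\cN(\kappa)$. By Proposition \ref{cone}(2), we can reorder them so that those with $\kappa\in S_{x,y}$ come first, as subobjects. Then $\cL_{x,y}$ is the extension of these by $\cK\{r\}$, and $\cK/\cL_{x,y}$ is an extension of the others.

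The function $\nu$ is subadditive, so $\cR=\bigoplus_{x,y}E^{\nu(x,y)}\fS$ is a $\ZZ^2$-graded algebra. Let $a_1$ and $a_2$ be the element $1$ placed in bidegrees $(-1,0)$ and $(0,-1)$. Let $a_3$ be the element $E$ placed in bidegree $(p-2,1)$. Then
\[
\cR=\fS[a_1,a_2,a_3]/(a_1^{p-2}a_2a_3-E),
\]
and $(a_1,a_2,a_3,p)$ is a regular sequence with quotient $k$.

\begin{lemm}\label{filtration}
The family $\cL=(\cL_{x,y})$ is a graded $\cR$-module with the following properties.
\begin{enumerate}
\item $\cL/(a_1,a_2,a_3)$ is the sum of the $\cN(0,i)$, placed in bidegrees $(-i,i)$.
\item $\cL_{x,y}=\cK$ for $x,y\ll0$. If one of $x,y$ is fixed and the other tends to $+\infty$, the tower $\cL_{x,y}$ is pro-isomorphic to the tower $\cK\{r\}$.
\item For $x\ll0$ and $y\gg0$, the map $\cK\to L\{-c\}$ induces an isomorphism $\cL_{x,y}\simeq L\{y\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $\mathcal D_{x,y}\{1\}=\mathcal D_{x+p-2,y+1}$. Hence $\mathcal D_{x,y}\{\nu(x',y')\}\subset\mathcal D_{x+x',y+y'}$. So the subcategory $\prod\mathcal D_{x,y}$ of graded objects is stable under $\cR\otimes-$, and the right adjoint of its inclusion carries $\cR$-modules to $\cR$-modules. We apply this to the constant family $\cK$.

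(1) By exactness of $\tau_{x,y}$, the component of $\cL/a_3$ in bidegree $(x,y)$ is $\tau_{x,y}(\cK/\cK\{1\})$. By \eqref{split}, this is the sum of the $\cN(0,i)$ with $x\le-i$ and $y\le i$. Now divide by $a_1$ and $a_2$.

(2) For $x,y\ll0$, the set $S_{x,y}$ contains all the indices $(r,r+i)$ that occur with $r\ge0$. For any $(x,y)$, it contains those with $r$ large. If $x$ or $y$ is large, it contains only indices with $r$ large. The assertions follow from the concrete description.

(3) By Proposition \ref{cone}(3) and the description of $\iota^*\iota_*$, we have $\RHom(\cL_{x,y},\iota_*\iota^*L\{s\})=0$ for $s<y$. So $\cL_{x,y}\to L\{-c\}$ factors through $L\{y\}$. We may test this map at the base point, which covers $\cB'$. There $\cN(r,s)$ is concentrated in weight $s$. Hence, for $x\ll0$, the complex $\cL_{x,y}$ is the part of $\cK$ of weights $\ge y$. We conclude by Lemma \ref{pieces}(2).
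\end{proof}

\subsection{Admissible complexes}

Consider finite free $\fS$-modules with a decomposition $C=\bigoplus_iC_i$. We call a linear map between two of them \emph{admissible} if its component from index $i$ to index $i'$ is divisible by $E^{\nu(i-i',\,i'-i)}$. Explicitly, it must be divisible by
\[
E^{i'-i}\quad\text{if }i'\ge i,\qquad\qquad E^{\lceil(i-i')/(p-2)\rceil}\quad\text{if }i'\le i .
\]
Admissible maps are stable under composition. An \emph{admissible complex} is a bounded complex $C$ with admissible differentials. For such a complex, $C'=\bigoplus_iE^iC_i$ is a subcomplex of $C[1/E]$, and $C/E$ is the direct sum of complexes $C_i/E$.

\begin{prop}\label{basis}
Let $V$ be small. There exist an admissible complex $C$ and quasi-isomorphisms
\[
C\simeq\RG(V),\qquad C'\simeq\varphi^*\RG(V),\qquad C_i/E\simeq R\Gamma(\Xb,\gr^i\DR(V)),
\]
under which the Frobenius becomes the inclusion $C'\subset C[1/E]$.
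\end{prop}

\begin{proof}
Write $L=V^\vee_\cO$ as a sum of Weyl modules, and let $\cL$ be the sum of the corresponding families. Then $\mathbb L=\Psi(\cL)$ is a graded complex of $\cR$-modules. By Proposition \ref{values}, its components are perfect over $\fS$, hence $(p,E)$-complete. By Lemma \ref{filtration}(2), it is derived complete, as a graded module, for each of $a_1,a_2,a_3$. By Lemma \ref{filtration}(1), $\mathbb L\otimes^L_\cR k$ has finite total dimension and lies in the bidegrees $(-i,i)$.

It follows that $\mathbb L$ is represented by a bounded complex of finite free graded $\cR$-modules with generators in these bidegrees. Indeed, let $q$ be the top cohomological degree of $\mathbb L\otimes^Lk$. Apply the derived Nakayama lemma successively to $a_1,a_2,a_3,p$. It shows that $H^{>q}(\mathbb L)=0$ and that $H^q(\mathbb L)\to H^q(\mathbb L\otimes^Lk)$ is onto. Lift a homogeneous basis, and pass to the cone of the resulting map from a free module. The cone is still complete, and its fibre has smaller dimension. The process stops, since a complete module with zero fibre is zero.

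Let $C_i^\vee$ be the free $\fS$-module on the generators of bidegree $(-i,i)$. The component of $\mathbb L$ for $x,y\ll0$ is $C^\vee=\bigoplus C^\vee_i$. A coefficient of the differential from $C^\vee_{i'}$ to $C^\vee_i$ lies in $\cR_{i-i',\,i'-i}$. So the dual complex $C$ is admissible. The component of $\mathbb L$ for $x\ll0$ and $y\gg0$ is the subcomplex $\bigoplus E^{y-i}C_i^\vee=E^y(C')^\vee$. The quasi-isomorphisms and the description of the Frobenius now follow from Lemma \ref{filtration} and Proposition \ref{values}.
\end{proof}

\section{Comparison theorem}\label{comparison}

\subsection{The \'etale specialization}

Choose a compatible system $p^\flat$ of $p$-power roots of $p$, and let $\Gamma_\infty\subset\operatorname{Gal}(\overline K/K)$ be its stabilizer. Map $\fS$ to $\WW(\Cp^\flat)$ by $u\mapsto[p^\flat]$. The next statement is the standard \'etale comparison (see \cite[Theorem 9.1]{BS22} and \cite{KY}). We recall the argument in our setting.

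\begin{prop}\label{etale}
For small $V$ there is a canonical isomorphism, compatible with $\varphi$ and $\Gamma_\infty$,
\[
\RG(V)\otimes_\fS\WW(\Cp^\flat)=R\Gamma_\et(X_{\overline K},\FF(V))\otimes_{\ZZ_p}\WW(\Cp^\flat).
\]
\end{prop}

\begin{proof}
Let $B^\bullet$ be the cosimplicial prism given by a finite cover by charts (Lemma \ref{charts}), base changed to $A_{\inf}$. By Artin--Schreier theory and tilting \cite[Section 3]{BS23}, the derived $\varphi$-invariants of $(\cP_V(B^j)/p^n)[1/E]$ compute the cohomology of the \'etale realization on the affinoid perfectoid space attached to the perfection of $B^j$.

These spaces form the \v Cech nerve of the pro-Kummer \'etale cover of $\Xb_{\Cp}$ obtained by extracting all $p$-power roots of the coordinates. On them the remaining logarithmic inertia has order prime to $p$, so it has no higher cohomology. Hence the $\varphi$-invariants of the left side modulo $p^n$ compute the Kummer \'etale cohomology of $\Xb_{\Cp}$. By purity \cite[Theorem 4.6.1]{DLLZ}, this is $R\Gamma_\et(X_{\overline K},\FF_n(V))$.

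The left side is perfect, and its Frobenius is invertible by Proposition \ref{basis}. Since $\Cp^\flat$ is algebraically closed, it is the base change of its $\varphi$-invariants. Pass to the limit over $n$.
\end{proof}

\subsection{The theorems}

In both theorems $X$ has Properties \ref{h1}--\ref{h3}; for example, $X$ is of Hodge type. The representation $V\in\Rep(G)$ is small, the degree $m$ is arbitrary, and $1\le n\le\infty$.

\begin{theo}\label{mainBK}
The $\fS$-module $\fM=H^m(\RG(V)\otimes^L_\cO\cO_n)$ has a decomposition
\[
\fM=\bigoplus_i\fM_i,\qquad\fM_i\simeq\fS\otimes_\cO H^m(\Xb_n,\gr^i\DR(V)),
\]
such that the Frobenius induces an isomorphism $\varphi^*\fM\simeq\bigoplus_iE^i\fM_i$. There are canonical isomorphisms
\[
H^m_\cris(\Xb_n/\cO_n,\Fb_n(V))=\varphi^*\fM/E\varphi^*\fM,\qquad H^m_\et(X_{\overline K},\FF_n(V))=(\fM\otimes_\fS\WW(\Cp^\flat))^{\varphi=1},
\]
and the second is $\Gamma_\infty$-equivariant.
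\end{theo}

\begin{theo}\label{main}
There are isomorphisms of $\cO$-modules
\[
H^m_{\et}(X_{\overline K},\FF_n(V))\otimes_{\ZZ_p}\cO\;\simeq\;H^m_{\cris}(\Xb_n/\cO_n,\Fb_n(V))\;\simeq\;\bigoplus_iH^m(\Xb_n,\gr^i\DR(V)).
\]
\end{theo}

Both are deduced from Proposition \ref{basis} by means of the next lemma.

\begin{lemm}\label{constant}
Let $C$ be an admissible complex such that $\varphi^*C$ is quasi-isomorphic to $C'$. Then, in the category of admissible complexes, $C$ is a direct sum of shifts of complexes $\fS$ and $[\fS\xrightarrow{p^a}\fS]$, with $a\ge0$, each lying in a single index $i$.
\end{lemm}

\begin{proof}
Call a bounded complex of finite free $\fS$-modules minimal if its differential vanishes modulo $(p,u)$. Two quasi-isomorphic minimal complexes are isomorphic.

We use induction on the total rank, and may assume that the differential $\delta$ of $C$ is not zero. Suppose that $p$ divides $\delta$. Since $(p,E)$ is a regular sequence, $\delta/p$ is admissible. The complexes $\varphi^*C$ and $C'$ are then minimal, hence isomorphic. So $(C,\delta/p)$ satisfies the hypothesis as well, and the conclusion for it implies the conclusion for $C$. We may therefore assume that $\delta\not\equiv0$ modulo $p$.

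Choose bases of the $C_i$. Let $v<\infty$ be the least $u$-adic valuation of an entry of $\delta$ modulo $p$. Suppose that $v\ge1$. Then $C$ and $\varphi^*C$ are minimal. The complex $C'$ has the same total rank as $\varphi^*C$, and the same cohomology modulo $(p,u)$. So it is minimal too, and it is isomorphic to $\varphi^*C$. Consequently all the entries of its differential have valuation at least $pv$ modulo $p$.

Take an entry $b$ of $\delta$ of valuation $v$, going from index $i$ to index $i'$. Since $E\equiv u$ modulo $p$, admissibility gives $i-i'\le(p-2)v$. The corresponding entry for $C'$ is $E^{i-i'}b$, whose valuation is at most $(p-1)v$. This is a contradiction.

Thus $v=0$, and some entry is a unit. It joins two basis vectors of the same index, because all other entries are divisible by $E$. Gaussian elimination by admissible maps splits off a summand $[\fS\xrightarrow{1}\fS]$. The complement satisfies the hypothesis and has smaller rank.
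\end{proof}

\begin{proof}[Proof of Theorems \ref{mainBK} and \ref{main}]
The complex $C$ of Proposition \ref{basis} satisfies the hypothesis of Lemma \ref{constant}. Admissible isomorphisms preserve $C'$ and the complexes $C_i/E$. We may therefore assume that
\[
C=\bigoplus_i\fS\otimes_\cO(C_i/E),\qquad C'=\bigoplus_iE^i\fS\otimes_\cO(C_i/E)
\]
as complexes. Reducing modulo $p^n$ and taking cohomology gives the decomposition of $\fM$ and the form of its Frobenius.

In particular the cohomology of $\varphi^*\RG(V)\otimes^L\cO_n$ has no $E$-torsion in any degree. So Lemma \ref{dR} gives the crystalline isomorphism. Proposition \ref{etale} gives
\[
\fM\otimes_\fS\WW(\Cp^\flat)=H^m_\et(X_{\overline K},\FF_n(V))\otimes_{\ZZ_p}\WW(\Cp^\flat),
\]
and hence the \'etale isomorphism. These identifications show that the three finitely generated $\cO$-modules of Theorem \ref{main} have the same elementary divisors.
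\end{proof}

\begin{coro}\label{hecke}
Let $X$ be proper of Hodge type, and let $L(\lambda)$ be a simple representation of $G_k$ whose highest weight satisfies \eqref{small}. For every $m$, the group $H^m_\et(X_{\overline K},L(\lambda)|_{G(\FF_p)})$ and the group $H^m_{\rm dR}(X_1,\cT\times^GL(\lambda))$ have the same semisimplification as modules over the Hecke algebra away from $p$.
\end{coro}

\begin{proof}
Let $V$ be the Weyl module over $\cO$, regarded as a $\ZZ_p$-representation. It is small, since its highest weights are the Galois conjugates of $\lambda$. Take $n=1$. By Theorem \ref{mainBK}, $\varphi^*\fM$ is free over $k[[u]]$. The Hecke correspondences are finite \'etale and compatible with $\cP$, so they act on it. The coefficient field $k$ acts as well.

Consider the summand on which the two actions of $k$ agree. Its fibre at $u=0$ is the de Rham group. Its base change to $\Cp^\flat$ is the \'etale group tensored over $k$ with $\Cp^\flat$. So every Hecke operator has the same characteristic polynomial on the two groups, and we conclude by the Brauer--Nesbitt theorem.
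\end{proof}

\subsection{The bound on the weights}\label{sharp}

\begin{rema}
For every odd $p$, Theorem \ref{main} is false if $p-2$ is replaced by $p$ in \eqref{small}. Take the Hilbert modular surface of a real quadratic field in which $p$ is inert, with full level $2^a$. Take $V$ with $V_\cO=(\Sym^{p-1}\otimes1)\oplus(1\otimes\Sym^{p-1})$, and take $m=n=1$. The congruence subgroup property holds \cite{Ser}, and the level at $2$ is a pro-$2$ group. So the dimension of $H^1_\et$ of a geometric component does not depend on $a$.

On the other hand $\Omega^1(\log D)=\omega_1^2\oplus\omega_2^2$. The first summand of $V_\cO$ contributes to $\gr^p\DR(V)$ the complex
\[
\omega_1^{p-1}\otimes\Omega^1(\log D)\to\omega_1^{p-3}\otimes\Omega^2(\log D),
\]
in degrees $1$ and $2$, whose kernel contains $\omega_1^{p+1}$. Multiplication by the partial Hasse invariant in $H^0(\omega_1^p\omega_2^{-1})$ \cite{Gor} therefore embeds $H^0(\Xb_1,\omega_1\omega_2)$ in $H^1(\Xb_1,\gr^p\DR(V))$. The dimension of $H^0(\omega_1\omega_2)$ on a component is unbounded as $a$ grows. Indeed, the square of the theta series is a form $g$ of parallel weight one and $2$-power level, whose expansion modulo $p$ is not constant. So the forms $g(2^jz)$ are linearly independent modulo $p$.
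\end{rema}

\begin{rema}
With $p+1$ in place of $p-2$, the first isomorphism of Theorem \ref{main} fails already for modular curves. (Failure for large weights is also observed in \cite{Ort}.) Take $V=\Sym^p$, $m=0$ and $n=1$. The $p$-th power of a nonzero form of weight one is a horizontal section of $\Fb_1(V)$. But $H^0_\et=0$, because $-1\in SL_2(\FF_p)$ acts on $V/p$ by $-1$.
\end{rema}

\begin{rema}
We do not know whether the theorems hold with $p-1$ in place of $p-2$. In type $A$, the proof of Lemma \ref{roots} then gives only $\langle\gamma,\mu\rangle\le r$, and the inequality used in Lemma \ref{constant} is no longer strict. The isomorphisms of Theorem \ref{main} are not canonical; the canonical link between the two cohomologies is $\fM$. We do not claim that the filtered $\varphi$-module $H^m_\cris$ alone determines the Galois action outside the Fontaine--Laffaille range.
\end{rema}

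\end{document}
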